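\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\A}{\mathbf A}
\newcommand{\s}{\mathscr S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\T}{\mathrm T}
\newcommand{\sm}{\smallsetminus}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title{Wonderful varieties from rank one}
\author{Claude}
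\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a short proof that wonderful varieties are classified by their spherical systems. Existence and uniqueness are both reduced to a vanishing theorem for the cotangent cohomology of a multicone over a flag variety. We prove this theorem one weight at a time, by restricting to open subsets where Bott's theorem applies.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected reductive complex algebraic group. {\em Wonderful $G$-varieties} are smooth complete $G$-varieties whose orbit closures are arranged like the coordinate subspaces of an affine space (see Definition~\ref{def:wonderful}). The first examples are flag varieties and the complete symmetric varieties of C.~De Concini and C.~Procesi \cite{DP83}.

In \cite{Lu01} D.~Luna attached to each wonderful variety a combinatorial object, its {\em spherical system}. The {\em Luna conjecture} states that every spherical system comes from exactly one wonderful variety. Luna proved it in type $\mathsf A$, and showed that it implies the classification of all spherical homogeneous spaces. Uniqueness was proved in general by I.~Losev \cite{Lo09}, and again by R.~Avdeev and S.~Cupit-Foutou \cite{AC18}. The proof of existence was completed by P.~Bravi and G.~Pezzini \cite{BP16}. It reduces the problem to the primitive systems \cite{BP14}, which are listed in \cite{B13}, and realizes these case by case with the help of several earlier classifications.

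In this paper we prove existence and uniqueness together, for all spherical systems. A system with set of spherical roots $\Sigma$ determines a multicone $Y$ over a flag variety, and the Cox ring of the variety we look for must be a deformation of $\C[Y]$ over $\C^\Sigma$. On each coordinate axis this deformation is supplied by a wonderful variety of rank $1$. We show that the deformations on the axes extend to $\C^\Sigma$ in exactly one way, because the invariant cotangent cohomology groups $\T^1$ and $\T^2$ of $Y$ vanish in every weight that involves at least two spherical roots (Theorem~\ref{thm:vanishing}).

The closest earlier work is the proof of the conjecture proposed by Cupit-Foutou \cite{CF08,CF09}. The plan of deforming $Y$, showing that there are no obstructions, and dividing the total space by a torus is hers. It builds on the moduli of multiplication laws of V.~Alexeev and M.~Brion \cite{AB05}, on \cite{Ja07,BC08}, and on Brion's description of the Cox ring \cite{Br07}. In \cite{CF09} the problem is reduced to spherically closed systems, and the tangent and obstruction spaces of an invariant Hilbert scheme are found by explicit computations in Lie algebra cohomology. The tangent space is also computed in \cite{BV16,AC18}.

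Our contribution is the proof of the vanishing, which replaces these computations. Given a weight, we restrict to an open subset of $Y$ chosen so that the weight is negative along the fibers of a map to a flag variety. The fibers are mostly linear spaces or quadric cones, up to a torus factor, and Bott's theorem gives the answer. Restricting cotangent cohomology to open subsets goes back to M.~Schlessinger \cite{Sc73}. For first order deformations, a criterion close to Lemma~\ref{lemma:restriction} appears in \cite{PV12,CF09}.

We quote the basic structure of wonderful varieties, including the fact that their invariants satisfy Luna's axioms. Beyond this, the only classification we use is the one in rank $1$, on which the definition of a spherical system rests; every inspection of cases concerns the thirteen rows of Table~\ref{table:roots}. We need neither the uniqueness theorem, nor spherical closures, nor invariant Hilbert schemes. On the other hand, unlike \cite{BP16}, our proof does not describe generic stabilizers.

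Section~\ref{s:classification} contains the statement and the facts that we quote about wonderful varieties. In Section~\ref{s:reduction} we deduce the classification from the vanishing theorem. Section~\ref{s:local} gives the local computations, and Section~\ref{s:proof} proves the vanishing theorem.

\section{Classification of wonderful varieties}\label{s:classification}

\subsection{Notations}
The ground field is $\C$. Let $B$ and $B_-$ be opposite Borel subgroups of $G$, let $T=B\cap B_-$, and let $S$ be the set of simple roots defined by $B$, numbered as in Bourbaki. We write $r_\alpha$ for the reflection in $\alpha$, $\rho$ for the half-sum of the positive roots, and $(\,,)$ for a scalar product invariant under the Weyl group. The {\em support} $\supp\gamma$ of a linear combination $\gamma$ of simple roots is the set of those with non-zero coefficient. The unipotent radical of a group $H$ is $H^u$. Tangent bundles are denoted by $\Theta$.

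Let $Q\supseteq B_-$ be a parabolic subgroup and $M$ a simple $Q$-module of highest weight $\lambda$. If $M$ has dimension $1$, the line bundle $G\times^QM$ on $G/Q$ is denoted by $\cL_\lambda$. By {\em Bott's theorem} \cite{Bo57}, $H^i(G/Q,G\times^QM)$ is zero unless $\lambda+\rho=w(\mu+\rho)$ with $\mu$ dominant and $w$ of length $i$, and in that case it is the simple $G$-module of highest weight $\mu$. So its $G$-invariants have dimension $1$ if $-\lambda$ belongs to
\[
\Lambda_i=\{\rho-w\rho \;|\; w \mbox{ has length } i\},
\]
and are zero otherwise. We have
\[
\Lambda_0=\{0\},\qquad \Lambda_1=S,\qquad \Lambda_2=\{\alpha+r_\alpha\alpha' \;|\; \alpha,\alpha'\in S,\ \alpha\neq\alpha'\}.
\]
If $m=-\langle\alpha^\vee,\alpha'\rangle$, then
\begin{equation}\label{eqn:Lambda2}
\alpha+r_\alpha\alpha'=(m+1)\alpha+\alpha',\qquad \langle\alpha^\vee,\alpha+r_\alpha\alpha'\rangle=m+2.
\end{equation}

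\subsection{Definitions and statement of the main result}

\begin{definition}\label{def:wonderful}
A smooth complete $G$-variety is {\em wonderful} of {\em rank} $r$ if it has $r$ smooth $G$-stable prime divisors that meet transversally, have a common point, and are such that the $G$-orbit closures are exactly the intersections of subfamilies of these divisors (the empty subfamily giving the whole variety).
\end{definition}

Let $X$ be wonderful. It has an open $B$-orbit \cite{Lu96}, whose stabilizer is a parabolic subgroup; $S^p_X$ is the set of simple roots of its Levi subgroup. The set $\Sigma_X$ of {\em spherical roots} consists of the $T$-weights of the normal space to the closed $G$-orbit at its $B_-$-fixed point. Each $\sigma\in\Sigma_X$ is the normal weight of one $G$-stable prime divisor $X^\sigma$. The other $B$-stable prime divisors are the {\em colors}. They form a basis of $\Pic X$, and the {\em Cartan pairing} is defined by $[X^\sigma]=\sum_Dc_X(D,\sigma)[D]$. A simple root $\alpha$ {\em moves} a color if the corresponding minimal parabolic subgroup containing $B$ does not stabilize it. Finally $\A_X$ is the set of colors moved by some root of $S\cap\Sigma_X$, endowed with $c_X$, and $\s_X=(S^p_X,\Sigma_X,\A_X)$.

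\begin{definition}[\cite{Lu01}]\label{def:system}
A {\em spherical $G$-system} $\s=(S^p,\Sigma,\A)$ consists of a subset $S^p\subseteq S$, a linearly independent set $\Sigma$ of characters of $T$, and a finite set $\A$ with a bilinear pairing $c\colon\Z\A\times\Z\Sigma\to\Z$. For $\alpha\in S\cap\Sigma$ put $\A(\alpha)=\{D\in\A\;|\;c(D,\alpha)=1\}$. The following is required for all $\sigma\in\Sigma$.
\begin{itemize}
\item[(A1)] If $D\in\A$ then $c(D,\sigma)\leq1$, with equality only when $\sigma\in S$.
\item[(A2)] Each $\A(\alpha)$ has two elements, and $\sum_{D\in\A(\alpha)}c(D,\sigma)=\langle\alpha^\vee,\sigma\rangle$.
\item[(A3)] The sets $\A(\alpha)$ cover $\A$.
\item[($\Sigma1$)] If $\alpha\in S$ and $2\alpha\in\Sigma\sm\{\sigma\}$, then $\langle\alpha^\vee,\sigma\rangle$ is even and $\leq0$.
\item[($\Sigma2$)] If $\alpha,\alpha'\in S$ are orthogonal and $\alpha+\alpha'\in\Sigma\cup2\Sigma$, then $\langle\alpha^\vee,\sigma\rangle=\langle\alpha'^\vee,\sigma\rangle$.
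\item[(S)] Some wonderful $G$-variety $X$ has $S^p_X=S^p$ and $\Sigma_X=\{\sigma\}$.
\end{itemize}
\end{definition}

Two simple roots as in ($\Sigma2$) will be called {\em linked}. As usual, the set $\A$ is considered up to bijections that preserve $c$. For every wonderful $X$ the triple $\s_X$ is a spherical system \cite{Lu01}.

\begin{theorem}\label{thm:luna}
For every spherical $G$-system $\s$ there is a wonderful $G$-variety $X$ with $\s_X=\s$, and $X$ is unique up to $G$-isomorphism.
\end{theorem}

We may assume that $G$ is semisimple and simply connected, and we do so from now on. Indeed, the radical of $G$ acts trivially on wonderful varieties, and by (F2) below a central subgroup acts trivially on $X$ if and only if all elements of $\Sigma_X$ are trivial on it. So the wonderful varieties and the spherical systems of a central quotient of $G$ are those of $G$ whose spherical roots are characters of that quotient.

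\subsection{Colors}
Fix a spherical system $\s=(S^p,\Sigma,\A)$. Let $P\supseteq B$ and $P_-\supseteq B_-$ be the parabolic subgroups associated with $S^p$, and set $L=P\cap P_-$ and $F=G/P_-$.

The set $\Delta$ of {\em colors} of $\s$ consists of $\A$ and of one element $D_\alpha$ for each $\alpha\in S\sm(S^p\cup\Sigma)$, where $D_\alpha$ and $D_{\alpha'}$ are identified if $\alpha$ and $\alpha'$ are linked. Put $\Delta(\alpha)=\varnothing$ if $\alpha\in S^p$, $\Delta(\alpha)=\A(\alpha)$ if $\alpha\in\Sigma$, and $\Delta(\alpha)=\{D_\alpha\}$ otherwise. Put $\epsilon_\alpha=2$ if $2\alpha\in\Sigma$ and $\epsilon_\alpha=1$ otherwise, and extend $c$ by $c(D_\alpha,\sigma)=\langle\alpha^\vee,\sigma\rangle/\epsilon_\alpha$.

We write $E_D$ for the coefficient of $D$ in $E\in\Z\Delta$, and define a character $\omega(E)$ of $P_-$ by
\begin{equation}\label{eqn:omega}
\langle\alpha^\vee,\omega(E)\rangle=\epsilon_\alpha\sum_{D\in\Delta(\alpha)}E_D\qquad(\alpha\in S).
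\end{equation}
The map $\omega$ sends $\sum_Dc(D,\sigma)D$ to $\sigma$. We may therefore regard $\Z\Sigma$ also as a sublattice of $\Z\Delta$, with $\gamma_D=c(D,\gamma)$. We abbreviate $\cL_{\omega(E)}$ to $\cL_E$.

If $X$ is wonderful and $\s_X=\s$, the following facts are standard; see \cite{Lu01}, \cite[\S\S2.1--2.2]{Br07} and \cite[\S30]{Ti11}.
\begin{itemize}
\item[(F1)] The closed orbit of $X$ is $F$. The set of colors of $X$ with the pairing $c_X$ is identified with $(\Delta,c)$, and $\Delta(\alpha)$ is the set of colors moved by $\alpha$.
\item[(F2)] The complement of the colors meets every $G$-orbit. It is $B$-isomorphic to $P^u\times\C^\Sigma$, where $T$ acts on $\C^\Sigma$ with weights $\Sigma$.
\item[(F3)] The canonical section of a color $D$ has $B$-weight $\omega(D)$. A divisor $E\in\Z\Delta$ is ample if all its coefficients are positive.
\end{itemize}

\subsection{Spherical roots}
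By axiom (S) and the classification in rank $1$ (\cite{A83,Br89}; see \cite[Table~1]{W96} and \cite[\S1.1.6]{BL11}), every $\sigma\in\Sigma$ is orthogonal to $S^p$ and appears in Table~\ref{table:roots}. Precisely, $\sigma$ is the listed element $\overline\sigma$, or possibly $\frac12\overline\sigma$ in the starred rows. In type $\mathsf D_3$ the middle vertex is $\alpha_1$.

\begin{table}[ht]
\caption{Spherical roots}\label{table:roots}
\small
\begin{tabular}{lllll}
 & $\supp\sigma$ & $\overline\sigma$ & $\supp\sigma\sm S^p$ & $W$\\
\hline
1 & $\mathsf A_1$ & $\alpha_1$ & $\alpha_1$ & $\C^2\oplus\C^2$\\
2 & $\mathsf A_1$ & $2\alpha_1$ & $\alpha_1$ & $S^2\C^2$\\
3* & $\mathsf A_1\times\mathsf A_1$ & $\alpha_1+\alpha_1'$ & $\alpha_1,\alpha_1'$ & $\C^2\otimes\C^2$\\
4 & $\mathsf A_n$, $n\geq2$ & $\alpha_1+\ldots+\alpha_n$ & $\alpha_1,\alpha_n$ & $\C^{n+1}\oplus(\C^{n+1})^*$\\
5* & $\mathsf B_n$, $n\geq2$ & $2(\alpha_1+\ldots+\alpha_n)$ & $\alpha_1$ & $\C^{2n+1}$\\
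6* & $\mathsf B_3$ & $\alpha_1+2\alpha_2+3\alpha_3$ & $\alpha_3$ & $\C^8$\\
7* & $\mathsf D_n$, $n\geq3$ & $2(\alpha_1+\ldots+\alpha_{n-2})+\alpha_{n-1}+\alpha_n$ & $\alpha_1$ & $\C^{2n}$\\
8* & $\mathsf G_2$ & $4\alpha_1+2\alpha_2$ & $\alpha_1$ & $\C^7$\\
\hline
9 & $\mathsf B_n$, $n\geq2$ & $\alpha_1+\ldots+\alpha_n$ & $\underline{\alpha_1},\alpha_n$ &\\
10 & $\mathsf C_n$, $n\geq3$ & $\alpha_1+2(\alpha_2+\ldots+\alpha_{n-1})+\alpha_n$ & $\alpha_1,\underline{\alpha_2}$ &\\
11 & $\mathsf G_2$ & $\alpha_1+\alpha_2$ & $\alpha_1,\underline{\alpha_2}$ &\\
12 & $\mathsf C_n$, $n\geq3$ & $\alpha_1+2(\alpha_2+\ldots+\alpha_{n-1})+\alpha_n$ & $\underline{\alpha_2}$ &\\
13 & $\mathsf F_4$ & $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ & $\underline{\alpha_4}$ &
\end{tabular}
\end{table}

We call $\sigma$ {\em quadric} if it is in rows 1--8; the last column is explained in Lemma~\ref{lemma:quadric}. In rows 9--13 the underlined root is the only simple root $\alpha$ with $\langle\alpha^\vee,\sigma\rangle>0$, and the value is $1$. The table also shows that distinct elements of $\Sigma$ have distinct supports.

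For $\alpha\in S\sm S^p$, let $K_\alpha$ be the connected component of $\alpha$ in the Dynkin diagram of $S^p\cup\{\alpha\}$. We say that $\sigma$ {\em occurs} in $\gamma\in\N\Sigma$ if its coefficient in $\gamma$ is non-zero.

\begin{lemma}\label{lemma:support}
Let $\gamma\in\N\Sigma$.
\begin{enumerate}
\item The support of $\gamma$ is the union of the sets $K_\alpha$ with $\alpha\in\supp\gamma\sm S^p$.
\item If $\alpha\in S\sm(S^p\cup\supp\gamma)$ is orthogonal to $\gamma$, then $K_\alpha$ is orthogonal to $\supp\gamma$.
\item At most $|\supp\gamma\sm S^p|$ spherical roots occur in $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A simple root that is orthogonal to $\gamma$ and adjacent to a root of $\supp\gamma$ belongs to $\supp\gamma$. Since $\gamma$ is orthogonal to $S^p$, this gives (2) and the inclusions $K_\alpha\subseteq\supp\gamma$ in (1). No non-zero vector in the span of $S^p$ is orthogonal to $S^p$. Hence no connected component of $\supp\gamma$ is contained in $S^p$, which completes (1), and $\Sigma$ is linearly independent modulo the span of $S^p$, which gives (3).
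\end{proof}

\section{Reduction to a vanishing theorem}\label{s:reduction}

The constructions of this section are versions of those in \cite{AB05,Br07,CF09}. We prove what we need of them.

\subsection{Multiplication laws}
For $E\in\N\Delta$ let $V_E=H^0(F,\cL_E)$, the simple $G$-module of highest weight $\omega(E)$. Set
\[
R_0=\bigoplus_{E\in\N\Delta}V_E,\qquad Y=\Spec R_0,
\]
and choose a highest weight vector $s_D\in V_D$ for each $D\in\Delta$. Gradings are by $\Z\Delta$ unless otherwise stated; they amount to actions of the torus $\TT=(\C^*)^\Delta$.

Let $\C[t]$ be the polynomial ring in $G$-invariant variables $t_\sigma$ of degree $\sigma$, for $\sigma\in\Sigma$. Its monomials are written $t^\gamma$ with $\gamma\in\N\Sigma$. The component of degree $E$ of $\C[t]\otimes R_0$ is
\begin{equation}\label{eqn:multfree}
\bigoplus_{\gamma\in\N\Sigma,\ E-\gamma\in\N\Delta}t^\gamma V_{E-\gamma}.
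\end{equation}
This sum is finite, because $\omega(E)-\gamma$ must be dominant, and its summands are pairwise non-isomorphic $G$-modules.

\begin{definition}
A {\em law} is a commutative, associative, graded, $G$-equivariant and $\C[t]$-bilinear multiplication on $\C[t]\otimes R_0$ that reduces to that of $R_0$ modulo the $t_\sigma$. For $\sigma\in\Sigma$, a {\em $\sigma$-law} is defined in the same way over $\C[t_\sigma]$.
\end{definition}

Write the product of $a,b\in R_0$ as $\sum_\gamma t^\gamma m_\gamma(a,b)$. Since (\ref{eqn:multfree}) is finite, a law is the same as a family of symmetric $G$-equivariant bilinear maps $m_\gamma\colon R_0\times R_0\to R_0$ of degree $-\gamma$, where $m_0$ is the product of $R_0$, such that for every $\gamma\in\N\Sigma$
\begin{equation}\label{eqn:assoc}
\sum_{\mu+\nu=\gamma}\Big(m_\mu\big(m_\nu(a,b),b'\big)-m_\mu\big(a,m_\nu(b,b')\big)\Big)=0\qquad(a,b,b'\in R_0).
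\end{equation}
For each $\sigma$ the maps $m_{k\sigma}$ form a $\sigma$-law, the {\em restriction} of the law. A $\sigma$-law is {\em trivial} if $m_{k\sigma}=0$ for all $k>0$. A law is {\em non-degenerate} if none of its restrictions is trivial.

\subsection{From laws to varieties}
Let $R$ be the algebra defined by a law. For $E\in\N\Delta$ the product $s^E=\prod_Ds_D^{E_D}$ in $R$ is a highest weight vector of $V_E$, by (\ref{eqn:multfree}). So $R$ is generated by the $t_\sigma$ and the $V_D$, and $R^{B^u}$ is the polynomial ring in the $t_\sigma$ and the $s_D$.

Thus $\Spec R$ is closed in $\C^\Sigma\times\prod_DV_D^*$. The torus $\TT$ acts freely on the open subscheme where the components in all the $V_D^*$ are non-zero. Let $X(R)$ be the quotient. It is a closed $G$-stable subscheme of a vector bundle over the product $\PP=\prod_D\PP(V_D^*)$ of the spaces of lines in the $V_D^*$. Let $\varphi\colon X(R)\to\PP$ be the projection.

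\begin{proposition}\label{prop:variety}
The scheme $X(R)$ is complete if and only if the law is non-degenerate. In that case it is a wonderful variety with spherical system $\s$.
\end{proposition}

\begin{proof}
Write $X=X(R)$ and $s=\prod_Ds_D$. Let $\PP_s$ and $X_s$ be the affine open subsets where no $s_D$ vanishes. Their $G$-translates cover $\PP$ and $X$, because the $V_D$ are simple, and $\C[X_s]$ is the part of degree $0$ of $R[s^{-1}]$.

{\em Local structure.} The stabilizer of the line $\C s$ is $P$. The local structure theorem \cite{BLV86} provides a $P$-equivariant map to $P/L$ from the open set $\{s\neq0\}$ of $\PP(V^*)$, where $V$ is the simple module generated by $s$. Composing, we get such a map on $X_s$, so $X_s\cong P^u\times\Spec\C[X_s]^{P^u}$. The highest weight vectors of the $L$-module $\C[X_s]^{P^u}$ are the $B$-eigenvectors of $\C[X_s]$. Up to scalars these are the monomials in the functions $x_\sigma=t_\sigma s^{-\sigma}$. The weight $-\sigma$ of $x_\sigma$ is a character of $L$, so these monomials span $\C[X_s]^{P^u}$. Therefore $X_s\cong P^u\times\C^\Sigma$, with coordinates $x_\sigma$ on the second factor.

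It follows that $X=GX_s$ is a smooth variety, and that the equations $t_\sigma=0$ define smooth $G$-stable prime divisors $X^\sigma$ that meet transversally. Each stratum defined by these divisors meets $X_s$ in one $B$-orbit, since $\Sigma$ is linearly independent, and is thus one $G$-orbit. The smallest stratum is $F$, with normal weights $\Sigma$. So if $X$ is complete, then it is wonderful with $S^p_X=S^p$ and $\Sigma_X=\Sigma$.

{\em Completeness.} If the restriction to $\sigma$ is trivial, then $\bigcap_{\sigma'\neq\sigma}X^{\sigma'}$ is the total space of a line bundle over $F$, so $X$ is not complete. Suppose that the law is non-degenerate, and let $R'\subseteq R$ be the subalgebra generated by the $V_D$. By (\ref{eqn:multfree}) it is the sum of some of the modules $t^\gamma V_E$, and it contains all the $V_E$. For each $\sigma$ we have $m_{k\sigma}\neq0$ for some $k>0$, so $R'$ contains $t_\sigma^ks^E$ for some $E$. Then $x_\sigma^k=t_\sigma^ks^E/s^{E+k\sigma}$ lies in $\varphi^*\C[\PP_s]$. Since the $x_\sigma$ generate $\C[X_s]$ over this ring, $\varphi$ is finite over $\PP_s$, hence over $\PP$. So $X$ is complete.

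{\em Colors.} Suppose that $X$ is complete. Its colors are the components of $X\sm X_s$. So $\divi s_D=\sum_Cn_{C,D}\,C$ with $n_{C,D}\in\N$, where $C$ runs over the colors of $X$, and each $C$ appears for some $D$. Let $\alpha\in S\cap\Sigma$. Pairing the weight of $s_D$ with $\alpha^\vee$ and using (F3), we see that $\sum_{C\in\A_X(\alpha)}n_{C,D}$ is $1$ if $D\in\A(\alpha)$ and $0$ otherwise. Both $\A_X(\alpha)$ and $\A(\alpha)$ have two elements. Hence each $C\in\A_X$ appears in $\divi s_D$ for exactly one $D=\iota(C)$, with multiplicity $1$, and $\iota$ maps each $\A_X(\alpha)$ bijectively onto $\A(\alpha)$. From
\[
\divi x_\sigma=X^\sigma-\sum_Dc(D,\sigma)\divi s_D
\]
we get $c_X(C,\sigma)=c(\iota(C),\sigma)$. The map $\iota\colon\A_X\to\A$ is surjective by (A3). If $\iota(C')=\iota(C)$ with $C\in\A_X(\alpha)$, then $c_X(C',\alpha)=1$, so $C'\in\A_X(\alpha)$ and $C'=C$. Thus $\s_X=\s$.
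\end{proof}

\subsection{From varieties to laws}

\begin{proposition}\label{prop:cox}
Let $X$ be wonderful with $\s_X=\s$. Its Cox ring
\[
R=\bigoplus_{E\in\Z\Delta}H^0(X,\cO_X(E))
\]
is the algebra of a non-degenerate law, and $X\cong X(R)$.
\end{proposition}

\begin{proof}
Let $t_\sigma$ and $s_D$ denote here the canonical sections of $X^\sigma$ and $D$. A $B$-eigensection has a $B$-stable divisor, so it is a multiple of a unique monomial $t^\gamma s^E$. Hence $R$ is the direct sum of the simple modules generated by these monomials. Restriction to $F$ kills the $t_\sigma$. By (F2) and (F3) it sends $s_D$ to a non-zero eigensection of weight $\omega(D)$, so it identifies $\cO_X(D)|_F$ with $\cL_D$ and the module generated by $s^E$ with $V_E$. Therefore $R$ is the algebra of a law.

By (F2) the linear systems $V_E$ have no base points. So evaluation of sections gives a $G$-morphism $X\to X(R)$. The inverse image of $X(R)_s$ is the complement of the colors, which is affine, and its coordinate ring is the part of degree $0$ of $R[s^{-1}]$. The morphism is thus an isomorphism over $X(R)_s$, hence everywhere. The law is non-degenerate by Proposition~\ref{prop:variety}.
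\end{proof}

\subsection{Rank one}

\begin{proposition}\label{prop:rankone}
For every $\sigma\in\Sigma$ there is a non-trivial $\sigma$-law.
\end{proposition}

\begin{proof}
Let $X'$ be a wonderful variety given by axiom (S), and mark with a prime the objects attached to $\s_{X'}$. Its Cox ring gives maps $m'_{k\sigma}$ on $R_0'$, by Proposition~\ref{prop:cox}. The set $\A'$ is empty unless $\sigma\in S$, in which case we identify it with $\A(\sigma)$.

For $E\in\Z\Delta$ there is a unique $\phi(E)\in\Z\Delta'$ that has the same coefficients as $E$ on $\A'$ and satisfies $\omega'(\phi(E))=\omega(E)$. Indeed, by (\ref{eqn:omega}) its coefficient at $D'_\alpha$ must be $(\epsilon_\alpha/\epsilon'_\alpha)\sum_{D\in\Delta(\alpha)}E_D$. This is an integer, and it takes the same value on two roots linked in $\s_{X'}$. The map $\phi$ is linear, fixes $\sigma$, and sends $\N\Delta$ into $\N\Delta'$. We have $V_E=V'_{\phi(E)}$ for $E\in\N\Delta$.

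Let $E\in\N\Delta$ and $k\geq0$, and suppose that $\phi(E-k\sigma)\in\N\Delta'$. We claim that $E-k\sigma\in\N\Delta$. Its coefficients outside $\A$ are non-negative because $\omega(E-k\sigma)$ is dominant. Its coefficients on $\A'$ are those of $\phi(E-k\sigma)$. For $D\in\A\sm\A'$ we have $\sigma_D\leq0$ by (A1). This proves the claim. Consequently the maps $m'_{k\sigma}$, restricted to the spaces $V'_{\phi(E_1)}\times V'_{\phi(E_2)}=V_{E_1}\times V_{E_2}$, define maps $m_{k\sigma}$ of degree $-k\sigma$ on $R_0$. They inherit the equations (\ref{eqn:assoc}), so they form a $\sigma$-law.

The divisor $H=\phi(\sum_{D\in\Delta}D)$ is ample by (F3), so the base point free system $V'_H$ defines a finite morphism on $X'$. If our $\sigma$-law were trivial, then $V'_H$ would generate in the Cox ring of $X'$ the algebra $\bigoplus_nH^0(F,\cL_{\omega'(nH)})$, and the image of this morphism would be $F$. This is impossible, since $\dim X'=\dim F+1$.
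\end{proof}

\subsection{Extension from the axes}
For an open subset $U\subseteq Y$ stable under $G\times\TT$, let $\mathbb L_U$ be its cotangent complex and $\T^i(U)=\Ext^i(\mathbb L_U,\cO_U)$. For $\gamma\in\N\Sigma$ we denote by
\[
\T^i_\gamma(U)=\T^i(U)^G_{-\gamma}
\]
the space of $G$-invariant elements of degree $-\gamma$. If $U$ is smooth then $\T^i(U)=H^i(U,\Theta_U)$. If $U$ is a local complete intersection in a smooth variety $M$, with normal bundle $\mathcal N$, then $\T^i(U)$ is the hypercohomology of the complex $\Theta_M|_U\to\mathcal N$, placed in degrees $0$ and $1$.

We use the standard obstruction theory \cite{LS67,Il71} in its equivariant form (see \cite{Ri80}), which is obtained by choosing generators, relations and liftings equivariantly. Let the reductive group $\Gamma=G\times\TT$ act on a local Artin algebra $A$, and let $I\subset A$ be a stable ideal annihilated by the maximal ideal. An equivariant flat deformation of $Y$ over $A/I$ lifts to $A$ if $(\T^2(Y)\otimes I)^\Gamma=0$. If liftings exist, their isomorphism classes form a torsor under $(\T^1(Y)\otimes I)^\Gamma$.

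\begin{lemma}\label{lemma:obstruction}
Let $\gamma\in\N\Sigma$ be non-zero. Suppose that $m_\nu$ is given for every proper divisor $t^\nu$ of $t^\gamma$, and that (\ref{eqn:assoc}) holds in these weights. Then (\ref{eqn:assoc}) in weight $\gamma$ is an inhomogeneous linear equation for $m_\gamma$, which has a solution if $\T^2_\gamma(Y)=0$. The space of solutions of the associated homogeneous equation is $\T^1_\gamma(Y)$.
\end{lemma}

\begin{proof}
Let $A$ be the quotient of $\C[t]$ by the monomials that do not divide $t^\gamma$, and let $I=\C t^\gamma$. By complete reducibility and (\ref{eqn:multfree}), an equivariant flat deformation of $R_0$ over $A$ has exactly one equivariant $A$-module isomorphism with $A\otimes R_0$ that reduces to the identity of $R_0$. The same holds over $A/I$. So the $m_\nu$ define a deformation over $A/I$, and the solutions $m_\gamma$ are the isomorphism classes of its liftings. Likewise, the solutions of the homogeneous equation are the classes of first order deformations with a parameter of degree $\gamma$.
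\end{proof}

We call $\gamma\in\N\Sigma$ {\em mixed} if at least two distinct spherical roots occur in it. A mixed element is never a multiple of a simple root.

\begin{theorem}\label{thm:vanishing}\
\begin{enumerate}
\item For every $\sigma\in\Sigma$ we have $\sum_{k>0}\dim\T^1_{k\sigma}(Y)\leq1$.
\item If $\gamma\in\N\Sigma$ is mixed, then $\T^1_\gamma(Y)=\T^2_\gamma(Y)=0$.
\end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{s:local} and~\ref{s:proof}. We first deduce the classification.

\begin{proof}[Proof of Theorem~\ref{thm:luna}]
Choose a $\sigma$-law for each $\sigma\in\Sigma$. By Lemma~\ref{lemma:obstruction}, Theorem~\ref{thm:vanishing}(2) and induction on $\gamma$, exactly one law has these restrictions. Existence now follows from Propositions~\ref{prop:rankone} and~\ref{prop:variety}.

For uniqueness, by Proposition~\ref{prop:cox} it suffices to show that two non-degenerate laws differ only by a rescaling of the $t_\sigma$, since this does not change $X(R)$. By the above, it suffices to show the same for two non-trivial $\sigma$-laws. In each of them the first non-zero term $m_{k\sigma}$ with $k>0$ is a non-zero element of $\T^1_{k\sigma}(Y)$. By Theorem~\ref{thm:vanishing}(1) the integer $k$ is the same for both, and the two terms are proportional. After rescaling $t_\sigma$ they are equal. All later terms then agree, because $\T^1_{l\sigma}(Y)=0$ for $l>k$.
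\end{proof}

\section{Localization techniques}\label{s:local}

From now on $\gamma$ is a non-zero element of $\N\Sigma$, and
\[
\A^+=\{D\in\A\;|\;\gamma_D>0\}.
\]

\subsection{Restriction to open subsets}
The variety $Y$ lies in $\prod_DV_D^*$. Let $v_D\in V_D^*$ be a lowest weight vector, and for $J\subseteq\Delta$ let $\C^J$ be the span of the $v_D$ with $D\in J$. Consider the vector bundle
\[
p\colon\widetilde Y=G\times^{P_-}\C^\Delta\to F.
\]
Its ring of regular functions is $R_0$. So the natural proper map $f\colon\widetilde Y\to Y$ is surjective and $f_*\cO_{\widetilde Y}=\cO_Y$. If $U\subseteq Y$ is open and stable under $G\times\TT$, then $f^{-1}(U)=G\times^{P_-}U_0$ with $U_0=U\cap\C^\Delta$. The group $P_-$ acts on $U_0$ through $\TT$, so
\begin{equation}\label{eqn:direct}
\big(R^qp_*\cO_{f^{-1}(U)}\big)_E=H^q(U_0,\cO)_E\otimes\cL_E,
\end{equation}
with trivial action of $G$ on the first factor.

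For $J\subseteq\Delta$ set
\[
Y_J=\{y\in Y\;|\;y_D\neq0\mbox{ for all }D\notin J\},\qquad S_J=\{\alpha\in S\;|\;\Delta(\alpha)\subseteq J\}.
\]
The parabolic subgroup $Q_J\supseteq P_-$ associated with $S_J$ is the common stabilizer of the lines $\C v_D$ with $D\notin J$. Hence $y\mapsto(\C y_D)_{D\notin J}$ is an affine morphism $\pi_J\colon Y_J\to G/Q_J$, and
\begin{equation}\label{eqn:YJ}
Y_J=G\times^{Q_J}\big((\C^*)^{\Delta\sm J}\times Z_J\big),\qquad\mbox{where } Z_J=Q_J\cdot\C^J\subseteq\prod_{D\in J}V_D^*.
\end{equation}
In particular
\begin{equation}\label{eqn:negative}
(\pi_{J*}\cO_{Y_J})_E=0\qquad\mbox{if $E_D<0$ for some $D\in J$.}
\end{equation}
If $S_J=S^p$, then $Z_J=\C^J$ and $f$ is an isomorphism over $Y_J$.

\begin{lemma}\label{lemma:restriction}
Let $U\subseteq Y$ be a non-empty open subset, stable under $G\times\TT$, that contains $Y_{\{D\}}$ for all $D\in\A^+$. Then the restriction $\T^i_\gamma(Y)\to\T^i_\gamma(U)$ is injective for $i=1$. If $\gamma$ is mixed, it is also injective for $i=2$.
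\end{lemma}

\begin{proof}
Resolve $R_0$ by a free differential graded algebra, starting from the generators $M_0=\bigoplus_DV_D$ and choosing all further generators equivariantly. This represents $\mathbb L_Y$ by a complex with terms $R_0\otimes M_j$, $j\geq0$, where $M_j$ is a finite-dimensional $G$-module with degrees in $\N\Delta$. We obtain a spectral sequence
\[
\mathrm E_1^{j,q}=\Hom^G\big(M_j,H^q(U,\cO)\big)_{-\gamma}\ \Longrightarrow\ \T^{j+q}_\gamma(U).
\]

We claim that $H^0(U,\cO)_E=(R_0)_E$ for all $E\in\N\Delta-\gamma$. By (\ref{eqn:direct}) it is enough to see that $E\in\N\Delta$ when the left side is non-zero. In that case $\omega(E)$ is dominant, so $E_D\geq0$ for $D\notin\A$. For $D\in\A^+$ we have $E_D\geq0$ because $U_0$ meets the hyperplane $\C^{\Delta\sm\{D\}}$. For $D\in\A\sm\A^+$ we have $E_D\geq-\gamma_D\geq0$. This proves the claim. So the row $q=0$ is the same for $U$ as for $Y$, and $\mathrm E_2^{j,0}=\T^j_\gamma(Y)$.

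The assertion for $i=1$ follows, and for $i=2$ it remains to show that
\[
\mathrm E_1^{0,1}=\bigoplus_D\Hom^G\big(V_D,H^1(U,\cO)_{D-\gamma}\big)
\]
is zero. Since $f_*\cO=\cO$, the space $H^1(U,\cO)$ embeds in $H^1(f^{-1}(U),\cO)$. By (\ref{eqn:direct}), every simple submodule of degree $D-\gamma$ is then isomorphic to $H^0(F,\cL_{D-\gamma})$ or to $H^1(F,\cL_{D-\gamma})$. By Bott's theorem neither is isomorphic to $V_D$, as $\gamma$ is not a multiple of a simple root.
\end{proof}

\subsection{Localization at a simple root}

\begin{lemma}\label{lemma:simple}
Suppose that $\A^+=\varnothing$. Let $\alpha$ be a simple root with $\langle\alpha^\vee,\gamma\rangle>0$, not linked to any other. Let $i=1$, or let $i=2$ and $\gamma$ be mixed, and suppose that $\gamma\notin\Lambda_i$. Then $\dim\T^i_\gamma(Y)$ is at most the number of decompositions
\[
\gamma=\beta+\delta,
\]
where $\beta$ is a positive root with $\alpha\in\supp\beta\subseteq K_\alpha$, and $\delta\in\Lambda_i\sm S^p$.
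\end{lemma}

\begin{proof}
Since $\A^+=\varnothing$ we have $\alpha\notin\Sigma$. Take $J=\{D_\alpha\}$, and write $Q=Q_J$ and $\pi=\pi_J$. Then $\gamma_{D_\alpha}>0$ and $S_J=S^p\cup\{\alpha\}$. The morphism $\pi^*\Omega_{G/Q}\to\mathbb L_{Y_J}$ gives a commutative square
\[
\begin{array}{ccc}
\T^i_\gamma(Y_J)&\longrightarrow&H^i(Y_J,\pi^*\Theta_{G/Q})^G_{-\gamma}\\
\downarrow&&\downarrow\\
H^i(Y_\varnothing,\Theta_{Y_\varnothing})^G_{-\gamma}&\stackrel{d\pi}{\longrightarrow}&H^i(Y_\varnothing,\pi^*\Theta_{G/Q})^G_{-\gamma},
\end{array}
\]
whose upper right corner is zero by (\ref{eqn:negative}). By Lemma~\ref{lemma:restriction}, $\T^i_\gamma(Y)$ embeds in the lower left corner, and its image is killed by $d\pi$. So it is a subquotient of $H^i(Y_\varnothing,\Theta_\pi)^G_{-\gamma}$, where $\Theta_\pi$ is the tangent bundle along the fibers of $\pi$.

Now $p\colon Y_\varnothing\to F$ is a principal $\TT$-bundle. So $(p_*\Theta_\pi)_{-\gamma}$ has a subbundle that is a sum of copies of $\cL_{-\gamma}$, and the quotient is associated with the $P_-$-module $(\Lie Q/\Lie P_-)\otimes\C_{-\gamma}$. The subbundle contributes nothing, as $\gamma\notin\Lambda_i$. The composition factors of the quotient have distinct highest weights $\beta-\gamma$, where $\beta$ is a positive root with $\alpha\in\supp\beta\subseteq K_\alpha$. These weights are dominant for $L$, so $\gamma-\beta\notin S^p$. We conclude by Bott's theorem.
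\end{proof}

\subsection{Quadric cones}
For $J\subseteq\Delta$ let $W_J$ be the linear span of $Z_J$. By (\ref{eqn:YJ}), $Y_J$ is closed in the smooth variety
\[
M_J=G\times^{Q_J}\big((\C^*)^{\Delta\sm J}\times W_J\big).
\]
For $E\in\Z\Delta$ we set $|E|_J=\sum_{D\in J}E_D$.

\begin{lemma}\label{lemma:ci}
Suppose that $Z_J$ is a complete intersection of quadrics in $W_J$, and that $|\gamma|_J>0$.
\begin{enumerate}
\item If $|\gamma|_J\geq3$, then $\T^i_\gamma(Y_J)=0$ for all $i$.
\item Suppose that $Z_J$ is defined by one non-degenerate quadratic form, and that $Y_J$ is defined in $M_J$ by a $G$-invariant function of degree $e\in\Z\Delta$. If $\gamma_D=e_D$ for all $D\in J$, then $\T^i_\gamma(Y_J)=H^{i-1}(G/Q_J,\cL_{e-\gamma})^G$. Otherwise $\T^i_\gamma(Y_J)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Push the complex $\Theta_{M_J}|_{Y_J}\to\mathcal N$ forward by the affine map $\pi_J$, and consider the $\Z$-grading given by $|\cdot|_J$. Functions have degree $\geq0$. Locally on $G/Q_J$, the first term is free over the functions on some generators of degree $0$ and on a basis of $W_J$, which has degree $-1$. The second term is free on generators of degree $-2$. So the complex is zero in degrees $\leq-3$, which gives (1).

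In case (2), the complex in degree $-1$ is the isomorphism $W_J\to W_J^*$ given by the quadratic form, tensored with the functions of degree $0$. In degree $-2$ only the second term remains, and its component of degree $-\gamma$ is $(\pi_{J*}\cO)_{e-\gamma}$, with $|e-\gamma|_J=0$. This is $\cL_{e-\gamma}$ if $e$ and $\gamma$ agree on $J$, and is zero otherwise by (\ref{eqn:negative}).
\end{proof}

\begin{lemma}\label{lemma:quadric}
Let $\tau\in\Sigma$ be quadric, and let $J$ be the union of the sets $\Delta(\alpha)$ with $\alpha\in\supp\tau$. Suppose that $(\gamma,\tau)>0$ and $\A^+\subseteq J$. Then $\dim\T^1_\gamma(Y)\leq1$, with equality only if $\gamma=\overline\tau$. If $\gamma$ is mixed, then $\T^1_\gamma(Y)=\T^2_\gamma(Y)=0$.
\end{lemma}

\begin{proof}
We first describe $J$. In rows 3--8 every $\alpha\in\supp\tau\sm S^p$ has $\langle\alpha^\vee,\tau\rangle>0$, so $\alpha,2\alpha\notin\Sigma$ by (A1), (A2) and ($\Sigma1$). In row 4 the roots $\alpha_1$ and $\alpha_n$ are not linked: they are adjacent if $n=2$, and otherwise their sum is not orthogonal to $\alpha_2\in S^p$. So in rows 1 and 4 the set $J$ has two elements, each with $\overline\tau_D=1$, and in the other rows it has one element, with $\overline\tau_D=2$. In all cases $|\gamma|_J$ is a positive multiple of $(\gamma,\tau)$. A root $\alpha\in S_J\sm S^p$ has $\langle\alpha^\vee,\tau\rangle>0$ by (\ref{eqn:omega}), so $S_J=S^p\cup\supp\tau$. Moreover $S^p\sm\supp\tau$ is orthogonal to $\supp\tau$.

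Hence $Z_J=G_\tau\cdot\C^J$, where $G_\tau$ is the semisimple subgroup with simple roots $\supp\tau$, and $W_J$ is the $G_\tau$-module $W$ of Table~\ref{table:roots}. In each row $Z_J$ is the zero set of a non-degenerate $G_\tau$-invariant quadratic form $q$. Indeed, in row 1 it consists of the pairs of linearly dependent vectors, in row 4 of the pairs $(v,\xi)$ with $\xi(v)=0$, and in the other rows $G_\tau$ is transitive on the isotropic lines of $W$.

The form $q$ has degree $E=\sum_{D\in J}\overline\tau_DD$. It is a $Q_J$-eigenvector, whose weight is orthogonal to $\supp\tau$ and differs from $\omega(E)$ by an element of the span of $\supp\tau$. These two conditions determine the weight, and $\omega(E)-\overline\tau$ satisfies them. Multiplying $q$ by the monomial of degree $\overline\tau-E$ on $(\C^*)^{\Delta\sm J}$, we get a $Q_J$-invariant function. So Lemma~\ref{lemma:ci}(2) applies with $e=\overline\tau$. Together with Bott's theorem and Lemma~\ref{lemma:restriction}, this proves the assertions on $\T^1$.

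Suppose that $\gamma$ is mixed and $\T^2_\gamma(Y)\neq0$. In the same way we find that $\gamma-\overline\tau$ is a simple root $\alpha'$, and that $c(D,\alpha')=0$ for all $D\in J$. In particular $\alpha'$ is orthogonal to $S_J$. Some $\sigma$ occurring in $\gamma$ has $\alpha'\in\supp\sigma\subseteq\supp\tau\cup\{\alpha'\}$. It is not in row 3, since a root linked to a root of $\supp\tau$ lies in $S_J$. So its support is connected, hence equal to $\{\alpha'\}$. Since $\alpha'$ has coefficient $1$ in $\gamma$, we get $\sigma=\alpha'$. Now $\langle\alpha'^\vee,\gamma\rangle=2$, so some $D\in\A(\alpha')$ lies in $\A^+\subseteq J$. This contradicts $c(D,\alpha')=0$.
\end{proof}

\section{Proof of the vanishing theorem}\label{s:proof}

We prove part (1) of Theorem~\ref{thm:vanishing} in \S\ref{s:pure}. The other three subsections prove part (2); in them $\gamma$ is mixed and $i\in\{1,2\}$.

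\subsection{Multiples of a spherical root}\label{s:pure}
Let $\gamma=k\sigma$. By (A1), the set $\A^+$ is $\A(\sigma)$ if $\sigma\in S$ and is empty otherwise. If $\sigma$ is quadric, Lemma~\ref{lemma:quadric} gives the result.

Otherwise let $\alpha$ be the root underlined in Table~\ref{table:roots}. By ($\Sigma2$) it is not linked to another root, so Lemma~\ref{lemma:simple} applies. In a decomposition $k\sigma=\beta+\delta$ we have $\delta\in\supp\sigma\sm S^p$. In rows 9--11, $\delta$ must be the root of $\supp\sigma$ outside $K_\alpha$, and $k=1$. In rows 12 and 13 we have $\delta=\alpha$. The coefficient of $\alpha$ is then $2k-1$ in $\beta$ and $2$ in the highest root of $K_\alpha$, so again $k=1$. There is thus at most one decomposition for all $k$ together, as required.

\subsection{Weights in $\Lambda_2$}\label{s:Lambda2}
Suppose that $\gamma=(m+1)\alpha+\alpha'$ as in (\ref{eqn:Lambda2}). Exactly two spherical roots occur in $\gamma$. Their non-zero coefficients are at least $1$, except for $\frac12(\alpha+\alpha')$. So only one of them, say $\sigma$, has $\alpha'$ in its support, and the other is $\tau\in\{\alpha,2\alpha\}$. We have $(\gamma,\tau)>0$. If $\A^+\subseteq\Delta(\alpha)$, we are done by Lemma~\ref{lemma:quadric}.

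Otherwise let $D$ be any element of $\A^+\sm\Delta(\alpha)$. By (A1) we have $c(D,\tau)\leq0$, hence $c(D,\sigma)>0$. So $\sigma=\alpha'$, $D\in\A(\alpha')$ and $c(D,\tau)=0$. If $\tau=2\alpha$, then $m+1$ is even, while $m$ is even by ($\Sigma1$). Therefore $\tau=\alpha$.

Take $J=\A(\alpha)\cup\A^+$; then $|\gamma|_J\geq m+3$. Let $\alpha''\in S_J\sm S^p$. If $\Delta(\alpha'')$ meets $\A(\alpha)$, then $\langle\alpha''^\vee,\alpha\rangle>0$ and $\alpha''=\alpha$. If not, then $\Delta(\alpha'')=\A(\alpha')=J\sm\A(\alpha)$, so $\alpha''=\alpha'$ and this root is orthogonal to $\alpha$. Hence $Z_J$ is the product of the quadric cone in $\C^2\oplus\C^2$ attached to $\alpha$ with either a line or the similar cone attached to $\alpha'$. Lemmas~\ref{lemma:ci}(1) and~\ref{lemma:restriction} give $\T^i_\gamma(Y)=0$.

\subsection{Weights with $\A^+\neq\varnothing$}\label{s:positive}
Suppose that $\gamma\notin\Lambda_2$ and $\A^+\neq\varnothing$. Let $U$ be the union of the sets $Y_J$, where $J$ runs over the subsets of $\A^+$ that contain no $\A(\alpha)$. For these $S_J=S^p$, so $U=G\times^{P_-}U_0$ is smooth. By Lemma~\ref{lemma:restriction} it suffices to show that $H^i(U,\Theta_U)^G_{-\gamma}=0$. Consider the exact sequence
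\[
0\to\bigoplus_{D\in\Delta}p^*\cL_{-D}\to\Theta_U\to p^*\Theta_F\to0,
\]
where $\cL_{-D}$ is placed in degree $-D$. By (\ref{eqn:direct}), all direct images on $F$ of the first term are, in degree $-\gamma$, sums of copies of $\cL_{-\gamma}$. They contribute nothing, because $\gamma\notin\Lambda_0\cup\Lambda_1\cup\Lambda_2$. The last term contributes the spaces
\[
H^q(U_0,\cO)_{-\gamma}\otimes H^{j}(F,\Theta_F\otimes\cL_{-\gamma})^G,\qquad j+q=i.
\]
The first factor is zero for $q=0$, since $\A^+\neq\varnothing$. If $\A^+$ contains no $\A(\alpha)$, then $U_0$ is affine and we are done.

So assume that $\A(\alpha)\subseteq\A^+$ for some $\alpha\in S\cap\Sigma$; then $\langle\alpha^\vee,\gamma\rangle\geq2$. We show that the second factor is zero for $j\leq1$. Let $Q\supset P_-$ be associated with $S^p\cup\{\alpha\}$. Since $\alpha$ is orthogonal to $S^p$, the map $\pi\colon F\to G/Q$ is a $\PP^1$-bundle, and we have
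\[
0\to\cL_{\alpha-\gamma}\to\Theta_F\otimes\cL_{-\gamma}\to\pi^*\Theta_{G/Q}\otimes\cL_{-\gamma}\to0.
\]
The first term has invariant cohomology in degree $\leq1$ only if $\gamma=\alpha+\alpha'$ with $\alpha'\in S\sm\{\alpha\}$. Then $\alpha'$ is orthogonal to $\alpha$ and $\gamma\in\Lambda_2$, which is excluded.

For the last term, we have $\pi_*\cL_{-\gamma}=0$ and $R^1\pi_*\cL_{-\gamma}\cong\pi_*\cL_{-\nu}$ with $\nu=r_\alpha\gamma+\alpha$. So it has no sections, and its $H^1$ is $H^0(F,\pi^*\Theta_{G/Q}\otimes\cL_{-\nu})$. A non-zero invariant of this space is a $P_-$-eigenvector of weight $\nu$ in $\Lie G/\Lie Q$. This module is dual to $\Lie Q^u$, which is generated as a $B_-$-module by the root spaces of weights $-\alpha'$, for $\alpha'\in S\sm(S^p\cup\{\alpha\})$. So $\nu$ is one of these roots $\alpha'$, and $\gamma=\alpha+r_\alpha\alpha'\in\Lambda_2$, which is again excluded.

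\subsection{Remaining cases}\label{s:remaining}
Suppose finally that $\gamma\notin\Lambda_2$ and $\A^+=\varnothing$. Assume that $\T^i_\gamma(Y)\neq0$; we derive a contradiction. By Lemma~\ref{lemma:quadric},
\begin{equation}\label{eqn:noquadric}
(\gamma,\sigma)\leq0\qquad\mbox{for every quadric }\sigma\in\Sigma.
\end{equation}
In particular, by ($\Sigma2$), a simple root $\alpha$ with $(\gamma,\alpha)>0$ is not linked to any other. For every such $\alpha$, Lemma~\ref{lemma:simple} gives
\begin{equation}\label{eqn:decomposition}
\gamma=\beta+\delta,\qquad\beta\mbox{ a positive root},\quad\supp\beta\subseteq K_\alpha,\quad\delta\in\Lambda_1\cup\Lambda_2.
\end{equation}

Since $(\gamma,\gamma)>0$, some $\tau$ occurring in $\gamma$ has $(\gamma,\tau)>0$. By (\ref{eqn:noquadric}) it is in rows 9--13, so if $G$ is simply laced the proof is complete. Choose $\alpha\in\supp\tau$ with $(\gamma,\alpha)>0$ and a decomposition (\ref{eqn:decomposition}), and set
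\[
K=K_\alpha\subseteq\supp\tau,\qquad C=\supp\gamma\sm K\subseteq\supp\delta.
\]
Then $|C|\leq2$, and $C\neq\varnothing$ by Lemma~\ref{lemma:support}(3).

In rows 12 and 13 we have $K=\supp\tau$ and $|K|\geq3$. We claim that in these rows $C$ is not orthogonal to $K$. Otherwise $\gamma$ has positive scalar product with its part supported on $C$, so $(\gamma,\alpha')>0$ for some $\alpha'\in C$. Then $K_{\alpha'}\subseteq C$, and (\ref{eqn:decomposition}) for $\alpha'$ gives $|K|\leq2$, a contradiction. The claim excludes row 13, because a subdiagram of type $\mathsf F_4$ is a connected component of $S$.

\subsubsection{}
Suppose that $C=\{\alpha'\}$. By Lemma~\ref{lemma:support}, $\alpha'\notin S^p$ and exactly one spherical root $\sigma\neq\tau$ occurs in $\gamma$. Its support is $K$, $K_{\alpha'}$ or $\supp\gamma$, and is different from $\supp\tau$.

In row 12 the root $\alpha'$ is attached to an end of $K$, by the claim. Then $K_{\alpha'}$ has type $\mathsf A_2$ and contains a root of $S^p$, while $\supp\gamma$ has type $\mathsf C_{n+1}$ or $\mathsf F_4$ and contains two non-adjacent roots outside $S^p$. Neither appears in Table~\ref{table:roots}.

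In rows 9--11 we have $\supp\tau=\supp\gamma$, so $\supp\sigma$ is $K$ or $K_{\alpha'}$. It has type $\mathsf A$, $\mathsf B$ or $\mathsf C$, and its only root outside $S^p$ is an end vertex. So $\sigma$ is quadric, and (\ref{eqn:noquadric}) gives $(\tau,\sigma)<0$. This is impossible in rows 9 and 10, where $\tau$ is dominant on its support. In row 11 it forces $\sigma$ to be a multiple of $\alpha_1$. Then $\gamma=a\alpha_1+b\alpha_2$ with integers $a>b$, and $2a\leq3b$ by (\ref{eqn:noquadric}). So $a\geq3$ and $\alpha=\beta=\alpha_2$. The only element of $\Lambda_1\cup\Lambda_2$ that can equal $\delta=a\alpha_1+(b-1)\alpha_2$ is therefore $4\alpha_1+\alpha_2$. This gives $(a,b)=(4,2)$, contradicting $2a\leq3b$.

\subsubsection{}
Suppose that $|C|=2$. Then $\supp\delta=C$, and $\beta$ is the part of $\gamma$ supported on $K$. Since $K$ has type $\mathsf A$, $\mathsf B$ or $\mathsf C$, some element of $K$ has coefficient at most $1$ in the root $\beta$. It has coefficient at least $1$ in $\tau$. So the support of $\gamma'=\gamma-\tau\in\N\Sigma\sm\{0\}$ does not contain $K$, and $\alpha\notin\supp\gamma'$ by Lemma~\ref{lemma:support}(1). In
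\[
0<\langle\alpha^\vee,\gamma\rangle=\langle\alpha^\vee,\tau\rangle+\langle\alpha^\vee,\gamma'\rangle
\]
the first summand is at most $1$ and the second is at most $0$. Hence $\alpha$ is the underlined root of $\tau$, and it is orthogonal to $\gamma'$. By Lemma~\ref{lemma:support}(2), $\supp\gamma'$ is orthogonal to $K$.

In row 12 we get $C=\supp\gamma'$, contradicting the claim. In rows 9--11 the set $\supp\tau\sm K$ consists of one root $\alpha'$, which is adjacent to $K$ and has coefficient $1$ in $\tau$. So $\alpha'\notin\supp\gamma'$. Thus $\gamma'=l\alpha''$ for some $l>0$, where $\alpha''$ is the other element of $C$, and $\alpha''$ or $2\alpha''$ belongs to $\Sigma$. Now $\delta=\alpha'+l\alpha''$ lies in $\Lambda_2$ and has coefficient $1$ at $\alpha'$, so $\delta=\alpha''+r_{\alpha''}\alpha'$. Since $\alpha''$ is orthogonal to $K$, (\ref{eqn:Lambda2}) gives
\[
\langle\alpha''^\vee,\gamma\rangle=\langle\alpha''^\vee,\delta\rangle\geq2,
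\]
which contradicts (\ref{eqn:noquadric}).

This completes the proof of Theorem~\ref{thm:vanishing}, and with it the proof of Theorem~\ref{thm:luna}.\qed

\end{document}
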